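# Uniformly finite homology and cocycle superrigidity of Bernoulli actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finitely generated group is non-amenable exactly when its uniformly finite homology vanishes in degree $0$. We prove that if it also vanishes in degree $1$, then every cocycle of a Bernoulli shift of the group, with values in a countable group, is cohomologous to a homomorphism. In the absence of finite normal subgroups, these actions are therefore W\*-superrigid. The hypothesis is a quasi-isometry invariant. It holds for every group quasi-isometric to an infinite Kazhdan group, and for fundamental groups of closed non-positively curved manifolds without flats of codimension one. For non-amenable exact groups we prove a converse: vanishing in degree $1$ is equivalent to cocycle superrigidity of all malleable actions weakly contained in the Bernoulli shift.

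## 0. Introduction

Let $\sigma$ be a measure preserving action of a countable group $G$ on a standard probability space $(X,\mu)$, and let $\Lambda$ be a countable group. A *cocycle* is a measurable map $c:G\times X\to\Lambda$ with $c(gh,x)=c(g,hx)c(h,x)$ a.e. Cocycles $c,c'$ are *cohomologous* if $c'(g,x)=\phi(gx)c(g,x)\phi(x)^{-1}$ for some measurable $\phi:X\to\Lambda$. We write $\mathrm H^1(\sigma,\Lambda)$ for the set of cohomology classes. In this paper, $\sigma$ is called *cocycle superrigid* if every cocycle into every countable group is cohomologous to a homomorphism.

By [S81] and [CW80], property (T) is equivalent to countability of the circle-valued $1$-cohomology of all ergodic actions. Popa and Sasyk [PSa07] showed that for Bernoulli shifts of Kazhdan groups this cohomology consists of characters. Popa [P06] enlarged the class of groups, computed the cohomology of many quotients of Bernoulli shifts, and raised the problem for groups with the Haagerup property. He then proved cocycle superrigidity of Bernoulli shifts for infinite Kazhdan groups and for non-amenable products of infinite groups ([P07], [P08]). These theorems underlie the W\*-superrigidity results of [I11] and [IPV13].

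Which groups have cocycle superrigid Bernoulli shifts is a central problem of the subject ([I18], Problem IV). The conjectured answer is the class of non-amenable groups with vanishing first $\ell^2$-Betti number. Peterson and Sinclair [PS12] proved that this vanishing is necessary for circle-valued cocycles, and that $L^2$-rigidity of the group von Neumann algebra is sufficient. Further positive results use inner amenability ([T20], [Dr26]), failure of proper proximality [Di24], or measure equivalence to a known example [BT18].

We give a criterion that depends only on the large scale geometry of $G$. Let $\mathrm H^{\rm uf}_*(G)$ be the uniformly finite homology of Block and Weinberger, with real coefficients. It is a quasi-isometry invariant, and $\mathrm H^{\rm uf}_0(G)=0$ if and only if $G$ is non-amenable [BW92]. Denote by $\mathcal N_1$ the class of finitely generated groups with
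$$\mathrm H^{\rm uf}_0(G)=\mathrm H^{\rm uf}_1(G)=0 .$$
The second condition says that every bounded divergence-free flow on the Cayley graph is a sum of circuits of bounded length with bounded coefficients.

Following [P06], a subgroup $H\subset G$ is *wq-normal* if for each proper subgroup $K\supset H$ of $G$ there is $g\notin K$ such that $K\cap gKg^{-1}$ is infinite. Let $w\mathcal N_1$ be the class of countable groups having a wq-normal subgroup in $\mathcal N_1$. Bernoulli shifts are taken over arbitrary non-trivial standard probability spaces.

**Theorem 1.** *$1^\circ$. If $G\in\mathcal N_1$ and $\sigma$ is a quotient of a Bernoulli shift of $G$, then $\mathrm H^1(\sigma,\Lambda)$ is countable for every countable group $\Lambda$.*

*$2^\circ$. If $G\in w\mathcal N_1$, then every Bernoulli shift of $G$ is cocycle superrigid.*

No finite presentation, exactness or soficity is assumed.

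A free ergodic action is *W\*-superrigid* if every free ergodic action with an isomorphic crossed product is conjugate to it, up to an isomorphism of the groups. Combining Theorem 1 with Zhao's theorem on uniqueness of Cartan subalgebras [Z26] gives:

**Corollary 2.** *If $G\in w\mathcal N_1$ has no non-trivial finite normal subgroup, then its Bernoulli shifts are W\*-superrigid. The class $\mathcal N_1$ contains:*

*(a) every finitely generated group quasi-isometric to an infinite Kazhdan group, or to a product of two finitely generated non-amenable groups;*

*(b) the fundamental group of every closed non-positively curved Riemannian manifold of dimension $n\ge3$ whose universal cover contains no flat of dimension $n-1$.*

Part (b) uses the linear filling inequalities of [LI26]. Besides many groups that are not hyperbolic, it includes groups with the Haagerup property, such as those of closed real hyperbolic manifolds. For all $G\in w\mathcal N_1$ we also compute the torsion in the circle-valued cohomology of the quotient actions of [P06] (see 2.8).

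The next result shows that $\mathrm H_1^{\rm uf}$ is the precise obstruction once weak limits of Bernoulli shifts are allowed. Among such actions it plays the role that property (T) has in [S81] and [CW80]. An action on $X$ is *malleable* if the flip of $X\times X$ lies in the identity component of the centralizer of the diagonal action (cf. [P06]). Weak containment and exactness are recalled in 3.1.

**Theorem 3.** *For a finitely generated, non-amenable, exact group $G$, the following are equivalent.*

*(i) $\mathrm H^{\rm uf}_1(G)=0$.*

*(ii) $\mathrm H^1(\sigma,\Lambda)$ is countable for every action $\sigma$ weakly contained in the Bernoulli shift and every countable group $\Lambda$.*

*(iii) Every malleable action weakly contained in the Bernoulli shift is cocycle superrigid.*

*If (i) fails, then (ii) and (iii) fail for a single free action, with $\Lambda=\mathbb Z$.*

Since exactness is also a quasi-isometry invariant ([HR00], [O00]), we obtain:

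**Corollary 4.** *Among finitely generated non-amenable exact groups, properties (ii) and (iii) are invariant under quasi-isometry.*

We do not prove the conjecture on the first $\ell^2$-Betti number. Nor is our condition necessary for superrigidity of the Bernoulli shift alone (see 3.6).

The proof of Theorem 1 follows Popa's deformation/rigidity scheme, in the form given in [Fu07]: nearby cocycles are cohomologous, and malleability then untwists them. For Kazhdan groups the first step comes from an invariant vector ([Hj05], [P07]). We replace it by an isoperimetric argument. Two nearby cocycles differ along a sparse random "hypersurface" in the Cayley graph. Over a Bernoulli shift, this hypersurface is a superposition of summable pieces with small boundary. Vanishing of $\mathrm H_1^{\rm uf}$ lets us shrink each piece, and iterating removes the hypersurface.

The fact that sparse factors of i.i.d. processes are almost amenable is due to Frączyk [Fr25]; see [CMP25] for trees. Our Lemma 2.2 is a version of his entropy support maps, which we derive from Föllmer's drift [Fo85]. Deducing a gap for cocycles from isoperimetry of small cochains is familiar from high-dimensional expanders [KKL16]. A relation between integral $\mathrm H_1^{\rm uf}$ and expansion appears in [BK20].

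Section 1 translates the homological hypothesis into inequalities and verifies it in examples. Section 2 proves Theorem 1 and its consequences, and Section 3 proves Theorem 3.

## 1. Uniformly finite homology in degrees 0 and 1

*1.1. Cochains.* Let $S$ be a finite symmetric generating set of $G$. We regard $(s,g)\in S\times G$ as an edge from $g$ to $sg$. A *cochain* is a function $\omega:S\times G\to\mathbb R$. For a word $r=s_n\cdots s_1$ in $S$, put $|r|=n$, $r_i=s_{i-1}\cdots s_1\in G$ (so $r_1=e$), and
$$\omega(r,g)=\sum_{i=1}^n\omega(s_i,r_ig).$$
A *relator* is a word representing $e$. For a finite set $R$ of relators, $d_R\omega$ is the function $(r,g)\mapsto\omega(r,g)$ on $R\times G$. For $f:G\to\mathbb R$, put $df(s,g)=f(sg)-f(g)$. Then $d_Rd=0$.

Write $\operatorname{dist}(\omega)=\inf\{\|\omega-df\|_1: f\in\ell^1(G)\}$. We consider two inequalities:
$$\|f\|_1\le K\|df\|_1\qquad (f\in\ell^1(G)),\tag{I$_0$}$$
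$$\operatorname{dist}(\omega)\le K\|d_R\omega\|_1\qquad(\omega\in\ell^1(S\times G)).\tag{I$_1$}$$

**1.2. Proposition.** *$G\in\mathcal N_1$ if and only if $(\mathrm I_0)$ and $(\mathrm I_1)$ hold for some $K\ge1$ and some finite set $R$ of relators.*

*Proof.* We have $\mathrm H_*^{\rm uf}(G)=\mathrm H_*(G,\ell^\infty(G))$; see [BD15]. Computing with the Cayley $2$-complex of all relators gives
$$\mathrm H_0^{\rm uf}=\ell^\infty(G)/\operatorname{ran}d^*,\qquad \mathrm H_1^{\rm uf}=\ker d^*\Big/\bigcup_R\operatorname{ran}d_R^* ,$$
where $d^*,d_R^*$ are the adjoints of the operators on $\ell^1$.

An operator between Banach spaces is bounded below if and only if its adjoint is onto. Thus $\mathrm H_0^{\rm uf}=0$ is equivalent to $(\mathrm I_0)$, and in that case $\operatorname{ran}d$ is closed. By the Baire and open mapping theorems, $\mathrm H_1^{\rm uf}=0$ if and only if $\operatorname{ran}d_R^*=\ker d^*$ for a single $R$. Since $\ker d^*$ is the dual of $\ell^1(S\times G)/\operatorname{ran}d$, this says that $d_R$ is bounded below on the quotient, which is $(\mathrm I_1)$. Q.E.D.

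The same proof applies to the cellular cochains of any simply connected cell complex on which $G$ acts freely and cocompactly.

**1.3. Proposition.** *Infinite Kazhdan groups, and products of two finitely generated non-amenable groups, belong to $\mathcal N_1$.*

*Proof.* These groups are non-amenable, so $(\mathrm I_0)$ holds. Suppose $(\mathrm I_1)$ fails for all $K$ and $R$. Then there are cochains $\omega_n$ with $\operatorname{dist}(\omega_n)=1$, $\|\omega_n\|_1\le2$ and $\|d_R\omega_n\|_1\to0$ for every $R$.

An ultrapower $V$ of $\ell^1(G)$ is an $L^1$-space. The element $b(g)=(\omega_n(v,\cdot))_n\in V$ does not depend on the word $v$ chosen to represent $g$. With $(f\circ h)(k)=f(hk)$, it satisfies $b(gh)=b(g)\circ h+b(h)$. Hence $f\cdot g=f\circ g-b(g)$ is an isometric right action on $V$. A fixed point would give $\operatorname{dist}(\omega_n)\to0$ along the ultrafilter. By [BGM12], an isometric action on an $L^1$-space with bounded orbits has a fixed point. So it suffices to show that $b$ is bounded.

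For a Kazhdan group this holds because $g\mapsto\|b(g)\|$ is conditionally negative definite. If $G=G_1\times G_2$, $g\in G_1$ and $h\in G_2$, then
$$\|b(h)\circ g-b(h)\|=\|b(g)\circ h-b(g)\|\le2\|b(g)\|.$$
Inequality $(\mathrm I_0)$ for $G_1$, summed over cosets, passes to $V$. It shows that $b$ is bounded on $G_2$. By symmetry $b$ is bounded on $G_1$. Q.E.D.

**1.4. Proposition.** *Let $M$ be a closed non-positively curved Riemannian manifold of dimension $n\ge3$ such that $\tilde M$ contains no $(n-1)$-flat. Then $\pi_1(M)\in\mathcal N_1$.*

*Proof.* We use the main theorem of [LI26]: in a proper cocompact CAT(0) space with no $(k+1)$-flat, $k\geq 1$, every compactly supported integral $k$-cycle has a filling whose mass is at most a constant times its own. We apply it to $\tilde M$ with $k=n-1$ and $k=n-2$.

Lift a smooth triangulation of $M$. By projecting onto a ball, we may take the fillings compactly supported. The deformation theorem [FF60] then gives the same linear inequality for finite simplicial cycles and finite simplicial fillings.

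Poincaré duality identifies simplicial $(n-j)$-chains with finitely supported $j$-cochains of the dual cell complex. So, for $j=0,1$ and each finitely supported integral $j$-cochain $\omega$, there is another one, $\omega'$, with $d\omega'=d\omega$ and $\|\omega'\|_1\le K\|d\omega\|_1$. If $j=0$, then $\omega'=\omega$. If $j=1$, then $\omega-\omega'$ is the coboundary of a finitely supported function, since $\mathrm H^1_c(\mathbb R^n)=0$. Scaling and density give the two inequalities for all real $\ell^1$-cochains. Q.E.D.

## 2. Cocycles of Bernoulli shifts and their quotients

We let $G$ act on $\operatorname{Prob}(G)$ by $(gp)(h)=p(g^{-1}h)$, and on $X_0^G$ by $(gx)_h=x_{g^{-1}h}$.

*2.1. Definition.* Let $G$ act on $(X,\mu)$, let $F\subset G$ be finite and let $\eta>0$. An $(F,\eta)$-*weight* for a measurable set $B\subset X$ is a measurable map $\xi:X\to\operatorname{Prob}(G)$ such that
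$$\int_{B\cap g^{-1}B}\|\xi(gx)-g\xi(x)\|_1\,d\mu(x)\le\eta\,\mu(B)\qquad(g\in F).\tag{2.1.1}$$
The action is *sparsely amenable* if for all $F,\eta$ there is $\delta>0$ such that every set of measure at most $\delta$ has an $(F,\eta)$-weight.

Taking conditional expectations of weights shows that this property passes to quotients.

**2.2. Lemma.** *Bernoulli shifts of any countable group are sparsely amenable.*

*Proof.* Since the property passes to quotients, we may take the base to be Wiener space. The coordinates are then independent Brownian motions $(W^h_t)_{0\le t\le1}$, $h\in G$, with joint filtration $\mathcal F_t$. Let $\mathcal H=L^2([0,1]\times G)$.

Let $D$ be a positive function on $X$, bounded away from $0$ and $\infty$, and put $M_t=\mathbb E[D\mid\mathcal F_t]$. By Itô's representation theorem there is a unique predictable $u^D\in L^2(X;\mathcal H)$ with
$$dM_t=M_t\sum_hu^D(t,h)\,dW^h_t .$$
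Uniqueness gives
$$u^{D\circ g}(x)(t,h)=u^D(gx)(t,gh).\tag{2.2.1}$$
Put $\ell_D=\log(D/\mathbb ED)$. By Itô's formula, $\ell_D=\int u^D\,dW-\frac12\|u^D\|^2$.

Under the probability measure $Q_D=(D/\mathbb ED)\mu$, the processes $\tilde W^h=W^h-\int u^D(t,h)\,dt$ are independent Brownian motions, by Girsanov's theorem. For a second function $D'$ of the same kind we get
$$\ell_D-\ell_{D'}=\int(u^D-u^{D'})\,d\tilde W+\tfrac12\|u^D-u^{D'}\|^2.\tag{2.2.2}$$
As $Q_D$ has bounded density, the stochastic integral has $Q_D$-mean zero and variance $\mathbb E_{Q_D}\|u^D-u^{D'}\|^2$.

Now let $0<\beta=\mu(B)\le1/6$ and $L=\log(1/2\beta)>1$. Put $D_0=1_B+\beta$ and $u=u^{D_0}$. Note that $\mathbb ED_0=2\beta$.

We first show that $u$ is large on most of $B$. Take $D=D_0$ and $D'=1$ in (2.2.2), and write it as $\ell_{D_0}=J+\frac12\|u\|^2$. Since $\ell_{D_0}\le\log(1/\beta)\le2L$, we have
$$\mathbb E_{Q_{D_0}}J^2=\mathbb E_{Q_{D_0}}\|u\|^2=2\,\mathbb E_{Q_{D_0}}\ell_{D_0}\le4L.$$
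On $B$ we have $\ell_{D_0}\ge L$, so there $\|u\|^2<L$ forces $J>L/2$. The density of $Q_{D_0}$ on $B$ is at least $1/2\beta$. Chebyshev's inequality therefore gives
$$\mu\big(B\cap\{\|u\|^2<L\}\big)\le32\beta/L.\tag{2.2.3}$$

Next fix $g\in G$. Put $C=B\cap g^{-1}B$, $v=u^{D_0\circ g}$ and $D=1_C+\beta$. For $D'=D_0$ and for $D'=D_0\circ g$ we have $D\le D'$ and $\mathbb ED'\le2\,\mathbb ED$, so $\ell_D-\ell_{D'}\le\log2$. By (2.2.2), both $\|u^D-u\|^2$ and $\|u^D-v\|^2$ have $Q_D$-mean at most $2\log2$. Hence
$$\int_C\|u-v\|^2\,d\mu\le2\beta\cdot8\log2\le12\beta.\tag{2.2.4}$$

Define
$$\xi(x)(h)=\|u(x)\|^{-2}\int_0^1u(x)(t,h)^2\,dt,$$
and put $\xi(x)=\delta_e$ where $u(x)=0$. Unit vectors $a,b\in\mathcal H$ satisfy $\|a^2-b^2\|_1\le2\|a-b\|$. With (2.2.1), this gives
$$\|\xi(gx)-g\xi(x)\|_1\le4\,\|u(x)-v(x)\|/\|u(x)\|$$
wherever $u(x)\ne0$; the bound is trivial if $v(x)=0$. By (2.2.3), (2.2.4) and Cauchy–Schwarz, the left side of (2.1.1) is at most
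$$4\sqrt{12}\,\beta/\sqrt L+64\beta/L\le80\beta/\sqrt L .$$
This holds for every $g$, and $L\to\infty$ as $\beta\to0$. Q.E.D.

Weights transfer inequalities from the group to the action. We begin with degree $0$.

**2.3. Lemma.** *Assume $(\mathrm I_0)$. If $E\subset X$ has an $(S,\eta)$-weight with $\eta\le1/(2K|S|)$, then*
$$\mu(E)\le2K\sum_{s\in S}\mu(E\,\triangle\, s^{-1}E).$$

*Proof.* Let $\xi$ be the weight and put $f_x(g)=1_E(gx)\,\xi(gx)(g)$. Substituting $g^{-1}x$ for $x$ in the term indexed by $g$ gives $\int\|f_x\|_1\,d\mu=\mu(E)$. The same substitution gives
$$\int\|df_x\|_1\,d\mu=\sum_s\int\|1_E(sx)\,s^{-1}\xi(sx)-1_E(x)\,\xi(x)\|_1\,d\mu\le\sum_s\mu(E\triangle s^{-1}E)+|S|\eta\,\mu(E).$$
Now apply $(\mathrm I_0)$ to each $f_x$. Q.E.D.

**2.4. Theorem.** *Let $G\in\mathcal N_1$ and let $\sigma$ be a sparsely amenable action of $G$ on $(X,\mu)$. There is $\varepsilon_0>0$ such that any two cocycles $c,c'$ into any countable group $\Lambda$ satisfying*
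$$2\sum_{s\in S}\mu\{x: c(s,x)\ne c'(s,x)\}\le\varepsilon_0$$
*are cohomologous. In particular, $\mathrm H^1(\sigma,\Lambda)$ is countable.*

*Proof.* Take $K,R$ from 1.2 and put
$$m=1+2K\sum_{r\in R}|r|^2,\qquad\eta=\frac1{4m(1+8K|S|)} .$$
Let $F$ consist of $S$ and all elements $r_ir_j^{-1}$ with $r\in R$. Take $\delta$ from 2.1 for $(F,\eta)$, and put $\varepsilon_0=\delta/8K$.

Give $Y=X\times\Lambda$ the product $\tilde\mu$ of $\mu$ and counting measure. The action
$$g(x,\lambda)=\big(gx,\;c'(g,x)\,\lambda\, c(g,x)^{-1}\big)$$
preserves $\tilde\mu$. Throughout, $x$ denotes the first coordinate of $y\in Y$. For $\Psi\in L^1(Y)$ put
$$\mathcal E(\Psi)=\sum_{s\in S}\|\Psi\circ s-\Psi\|_1 .$$
For measurable $\phi:X\to\Lambda$, let $1_\phi$ be the indicator function of its graph. We must find $\phi$ with $\mathcal E(1_\phi)=0$. By assumption, the constant map $\phi=e$ has $\mathcal E(1_\phi)\le\varepsilon_0$. We prove the following.

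(2.4.1) *If $\mathcal E(1_\phi)=\varepsilon\le\varepsilon_0$, then there is $\phi'$ with $\mathcal E(1_{\phi'})\le\varepsilon/2$ and $\mu\{\phi'\ne\phi\}\le8K\varepsilon$.*

Iterating (2.4.1) gives a sequence of maps that is eventually constant at a.e. point, by Borel–Cantelli. Its limit has $\mathcal E=0$. The last assertion of the theorem follows because the space of cocycles is separable for convergence in measure.

*Step 1: decomposition.* Put $a(s,y)=1_\phi(sy)-1_\phi(y)$. Let $B$ be the set of $x$ such that $a(s,(x,\lambda))\ne0$ for some $s$ and $\lambda$. Then $\mu(B)\le\varepsilon\le\delta$ and
$$\sum_\lambda|a(s,(x,\lambda))|\le2\cdot1_B(x).$$
Let $\xi$ be an $(F,\eta)$-weight for $B$. For $y\in Y$, define a cochain on $G$ by
$$\omega_y(s,g)=a(s,gy)\,\xi(gx)(g).$$
Since $\xi(x)$ is a probability measure and $\tilde\mu$ is invariant,
$$\sum_g\omega_{g^{-1}y}(s,g)=a(s,y),\qquad\int\|\omega_y\|_1\,d\tilde\mu=\varepsilon.\tag{2.4.2}$$

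For $r=s_n\cdots s_1\in R$, invariance of $\tilde\mu$ also gives
$$\int\sum_g|\omega_y(r,g)|\,d\tilde\mu=\int\Big\|\sum_ia(s_i,r_iy)\;r_i^{-1}\xi(r_ix)\Big\|_1\,d\tilde\mu .$$
The coefficients $a(s_i,r_iy)$ add up to $0$, because $r$ is a relator. They vanish unless $r_ix\in B$. We may therefore subtract $r_j^{-1}\xi(r_jx)$ from each of the vectors, where $j$ is the least index with $r_jx\in B$. Summing over the fibre $\Lambda$ and using (2.1.1), the integral is at most
$$2\sum_{i,j}\int_{r_i^{-1}B\cap r_j^{-1}B}\|r_i^{-1}\xi(r_ix)-r_j^{-1}\xi(r_jx)\|_1\,d\mu\le2|r|^2\eta\,\varepsilon.\tag{2.4.3}$$

*Step 2: shrinking the pieces.* By $(\mathrm I_1)$ we can choose $f_y\in\ell^1(G)$ with
$$\|\omega_y-df_y\|_1\le K\|d_R\omega_y\|_1+\eta\|\omega_y\|_1 .$$
To make the choice measurable, take the first suitable term of a fixed dense sequence containing $0$. From (2.4.2), (2.4.3) and $(\mathrm I_0)$,
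$$\int\|\omega_y-df_y\|_1\,d\tilde\mu\le m\eta\varepsilon,\qquad\int\|f_y\|_1\,d\tilde\mu\le K(1+m\eta)\varepsilon\le2K\varepsilon .$$
Put $\Phi(y)=\sum_gf_{g^{-1}y}(g)$. Then $\|\Phi\|_1\le2K\varepsilon$. Replacing $g$ by $sg$ in the sum for $\Phi(sy)$ shows that
$$\Phi(sy)-\Phi(y)=\sum_gdf_{g^{-1}y}(s,g).$$
Comparing with (2.4.2), the function $\Psi=1_\phi-\Phi$ satisfies $\mathcal E(\Psi)\le m\eta\varepsilon$.

*Step 3: rounding to a graph.* We have $\int_{1/4}^{3/4}\mathcal E(1_{\{\Psi>t\}})\,dt\le\mathcal E(\Psi)$. So for some $t\in(1/4,3/4)$, the set $A=\{\Psi>t\}$ satisfies $\mathcal E(1_A)\le2m\eta\varepsilon$. Wherever $1_A\ne1_\phi$ we have $|\Phi|\ge1/4$, so $\|1_A-1_\phi\|_1\le8K\varepsilon$.

Let $E$ be the set of $x$ over which $A$ does not have exactly one point. Then $\mu(E)\le8K\varepsilon\le\delta$. If $x\in E\triangle s^{-1}E$, then $s$ does not carry the fibre of $A$ over $x$ onto its fibre over $sx$. Hence $\sum_s\mu(E\triangle s^{-1}E)\le\mathcal E(1_A)$, and Lemma 2.3 gives $\mu(E)\le2K\,\mathcal E(1_A)$.

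For $x\notin E$, let $(x,\phi'(x))$ be the point of $A$ over $x$. On $E$ put $\phi'=\phi$. Then $\mu\{\phi'\ne\phi\}\le8K\varepsilon$ and
$$\mathcal E(1_{\phi'})\le\mathcal E(1_A)+4|S|\,\mu(E)\le(1+8K|S|)\cdot2m\eta\varepsilon=\varepsilon/2 .$$
This proves (2.4.1). Q.E.D.

The next lemma is Popa's untwisting criterion ([P07]; see also [Fu07]). We include its proof, which is short for countable targets.

**2.5. Lemma.** *Let $G$ act on probability spaces $X$ and $T$, with $X^4$ and $X^2\times T^2$ ergodic. Let $c$ be a cocycle on $X$ with values in a countable group. If $c(g,x)$ and $c(g,x')$ are cohomologous as cocycles of the variable $(x',x,\tau)\in X^2\times T$, then $c$ is cohomologous to a homomorphism.*

*Proof.* We are given $\phi$ with
$$\phi(gx',gx,g\tau)=c(g,x')\,\phi(x',x,\tau)\,c(g,x)^{-1}.\tag{2.5.1}$$
The set where $\phi(x',x,\tau)=\phi(x',x,\tau')$ is invariant in $X^2\times T^2$. It has positive measure because the target is countable. So it is conull, and $\phi=\phi(x',x)$.

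The function $\phi(x'',x')^{-1}\phi(x'',x)$ also satisfies (2.5.1), with $x''\in X$ in place of $\tau$. By the same argument it does not depend on $x''$. Fixing a typical $x''$ and putting $b=\phi(x'',\cdot)$, we find that $b(x')^{-1}b(x)$ satisfies (2.5.1). Equivalently,
$$b(gx)\,c(g,x)\,b(x)^{-1}=b(gx')\,c(g,x')\,b(x')^{-1}$$
for a.e. $(x,x')$. Thus the left side depends only on $g$. Q.E.D.

*2.6. Proof of Theorem 1.* Part $1^\circ$ follows from 2.2 and 2.4.

For $2^\circ$, first let $G\in\mathcal N_1$. Let $c$ be a cocycle on $X=X_0^G$, and put $T=[0,1]^G$. Then $X^2\times T$ is a Bernoulli shift. For $0\le t\le1$ define $x^t\in X$ by $x^t_h=x'_h$ if $\tau_h\le t$, and $x^t_h=x_h$ otherwise. Each map $(x',x,\tau)\mapsto x^t$ is equivariant and measure preserving, so $c_t=c(\cdot,x^t)$ is a cocycle.

Approximating $c(s,\cdot)$ by functions of finitely many coordinates shows that $t\mapsto c_t$ is continuous in measure. By 2.4, the class of $c_t$ is locally constant. Thus $c_0$ and $c_1$ are cohomologous, and 2.5 applies.

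Now let $H\in\mathcal N_1$ be wq-normal in $G$. We argue as in [P06, 2.4]. The restriction of a Bernoulli shift of $G$ to $H$ is a Bernoulli shift of $H$. So, after changing $c$ within its class, the subgroup
$$G_0=\{g: c(g,\cdot)\text{ is a.e. constant}\}$$
contains $H$. Suppose $G_1=G_0\cap g^{-1}G_0g$ is infinite. For $k\in G_1$ we have $c(g,kx)=c(gkg^{-1})\,c(g,x)\,c(k)^{-1}$. Hence the set $\{(x,x'):c(g,x)=c(g,x')\}$ is $G_1$-invariant. It has positive measure, so it is conull by mixing, and $g\in G_0$. By wq-normality, $G_0=G$. Q.E.D.

*2.7. Proof of Corollary 2.* The group $G$ is non-amenable. By [Z26], for any Bernoulli shift of such a group, $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes G$ up to unitary conjugacy. So a free ergodic action with an isomorphic crossed product is orbit equivalent to the shift.

By [P07, §5], if $G$ has no non-trivial finite normal subgroup, a free, weakly mixing, cocycle superrigid action of $G$ is conjugate to every free action orbit equivalent to it. This proves W\*-superrigidity. Parts (a) and (b) follow from 1.3, 1.4 and the quasi-isometry invariance of $\mathrm H_*^{\rm uf}$. Q.E.D.

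For a countable abelian group $A$, let $\sigma_A$ be the quotient of a Bernoulli shift constructed in [P06, 2.10].

**2.8. Corollary.** *If $G\in w\mathcal N_1$, then the torsion subgroup of $\mathrm H^1(\sigma_A,\mathbb T)$ is isomorphic to that of $\operatorname{Char}(G)\times A$.*

*Proof.* By [P06, 2.9] and its proof, $\operatorname{Char}(G)\times A$ embeds in $\mathrm H^1(\sigma_A,\mathbb T)$. The image contains every class whose lift to the Bernoulli shift is cohomologous to a character.

Suppose $c^n$ is the coboundary of $u$. Dividing $c$ by the coboundary of a measurable $n$-th root of $u$ gives a cocycle with values in the $n$-th roots of unity. By Theorem 1, its class lies in the image. Q.E.D.

## 3. Actions weakly contained in the Bernoulli shift

In this section $G$ is finitely generated, non-amenable and exact.

*3.1. Exactness and weak containment.* By [O00] and [HR00], exactness means that for every finite $F\subset G$ and $\eta>0$ there are a finite set $P\subset G$ and probability measures $\alpha_h$ on $P$, $h\in G$, with
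$$\|\alpha_{gh}-g\alpha_h\|_1\le\eta\qquad(g\in F,\ h\in G).\tag{3.1.1}$$

An action on $X$ is *weakly contained in the Bernoulli shift* if, for each finite-valued measurable function $f$ on $X$, the law of $(f(gx))_{g\in G}$ is a weak limit of laws obtained in the same way from $[0,1]^G$; see [Ke10]. This class of actions is closed under finite products.

Non-amenability gives a constant $K_2$ with $\|f\|_2\le K_2\|df\|_2$ on $\ell^2(G)$. The mean zero functions on a Bernoulli shift form a subrepresentation of a multiple of the regular representation. So every action weakly contained in the Bernoulli shift satisfies
$$\operatorname{Var}(\phi)\le K_2^2\sum_s\|\phi\circ s-\phi\|_2^2\qquad(\phi\in L^2(X)).\tag{3.1.2}$$
In particular, all its powers are ergodic. Applying (3.1.2) to truncations shows that a measurable real function $\phi$ with $\phi\circ s-\phi\in L^2$ for all $s\in S$ is itself in $L^2$.

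The next lemma is close to the results of [Fr25] on exact groups.

**3.2. Lemma.** *Every action weakly contained in the Bernoulli shift is sparsely amenable.*

*Proof.* Fix $F,\eta$. Take $\delta$ from 2.2 and $P,\alpha$ from (3.1.1). If $\xi$ is an $(F,\eta)$-weight for a set, then $\sum_h\xi(x)(h)\,\alpha_h$ is an $(F,2\eta)$-weight for it, with values in the compact set $\operatorname{Prob}(P)$.

Let $B\subset X$ have measure less than $\delta$. Choose $B_n\subset[0,1]^G$ whose indicator processes converge in law to that of $B$. For large $n$, $B_n$ has an $(F,2\eta)$-weight $\xi_n$ with values in $\operatorname{Prob}(P)$. The laws of $(1_{B_n}(gx),\xi_n(gx))_g$ have an invariant limit point on $(\{0,1\}\times\operatorname{Prob}(P))^G$.

Both sides of (2.1.1) are integrals of continuous functions on this space, so the inequality holds in the limit. Take the conditional expectation of the limiting weight onto $\{0,1\}^G$ and pull it back to $X$. The result is an $(F,2\eta)$-weight for $B$. Q.E.D.

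For the converse, we first extract from the failure of $(\mathrm I_1)$ finite hypersurfaces that have small boundary and cannot be shrunk.

**3.3. Lemma.** *Assume $\mathrm H_1^{\rm uf}(G)\ne0$. There is $\gamma>0$ with the following property. For every finite set $R$ of relators and every $n\ge1$, there is a non-zero finitely supported cochain $\zeta$ with values in $\{0,\pm1\}$ such that*
$$\|d_R\zeta\|_1\le\|\zeta\|_1/n,\qquad\|\zeta-df\|_2^2\ge\gamma\|\zeta\|_1$$
*for all finitely supported $f:G\to\mathbb R$.*

*Proof.* Choose $0<\eta\le1/2$ with $27n\eta\sum_{r\in R}|r|\le1$. Let $F$ consist of $e$ and all $r_i$ with $r\in R$. Take $P,\alpha$ from (3.1.1) and put $p_k(h)=\alpha_h(hk^{-1})$. Then $p_k$ is supported in $Pk$, and
$$\sum_kp_k(h)=1,\qquad\sum_k|p_k(gh)-p_k(h)|\le\eta\quad(g\in F).$$

Fix a word $\bar g$ for each $g\in G$. Given a cochain $\omega$, define functions $f_k$ on $G$ by $f_k(gk)=\omega(\bar g,k)$. If $v$ is a word representing $(sg)^{-1}$, then
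$$(df_k-\omega)(s,gk)=\omega(v\,\overline{sg},k)-\omega(v\,s\,\bar g,k),$$
and both words on the right are relators. Since $(\mathrm I_1)$ fails for every constant and every finite set of relators, we can choose $\omega$ with $\operatorname{dist}(\omega)=1$, $\|\omega\|_1\le2$ and
$$\sum_k\sum_{s\in S}\sum_{h\in FPk}|(df_k-\omega)(s,h)|\le\eta.\tag{3.3.1}$$
By Hahn–Banach there is $z\in\ker d^*$ with $\|z\|_\infty\le1$ and $\langle z,\omega\rangle=1$.

For $(k,a,b)\in G\times(0,1)\times\mathbb R$, consider the finitely supported $\{0,\pm1\}$-valued cochain
$$\zeta_{k,a,b}(s,h)=1_{\{p_k>a\}}(h)\cdot d1_{\{f_k>b\}}(s,h).$$
Write $\int$ for summation over $k$ and Lebesgue integration over $a,b$. Then $\int\zeta(s,h)=\sum_kp_k(h)\,df_k(s,h)$, and the same holds with absolute values. By (3.3.1),
$$\int\langle z,\zeta\rangle\ge1-\eta\ge\tfrac12,\qquad\int\|\zeta\|_1\le3 .$$

For $r=s_{|r|}\cdots s_1\in R$, the sum of $d1_{\{f_k>b\}}$ along $r$ is zero. So we may subtract $1_{\{p_k>a\}}(h)$ from each coefficient in $\zeta(r,h)$. This gives
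$$\int\sum_h|\zeta(r,h)|\le\sum_i\sum_{k,h}|p_k(r_ih)-p_k(h)|\,|df_k(s_i,r_ih)|\le|r|\,(\eta\|\omega\|_1+\eta)\le3|r|\eta .$$
Here we used (3.3.1), noting that only terms with $r_ih\in FPk$ are non-zero. It follows that $\int(\|\zeta\|_1+9n\|d_R\zeta\|_1)\le4$. So some $\zeta$ in the family satisfies
$$\|\zeta\|_1\ge\operatorname{dist}(\zeta)\ge\langle z,\zeta\rangle>\tfrac1{10}\big(\|\zeta\|_1+9n\|d_R\zeta\|_1\big).$$
Thus $\zeta\ne0$, $\|d_R\zeta\|_1\le\|\zeta\|_1/n$ and $\operatorname{dist}(\zeta)\ge\|\zeta\|_1/10$.

Finally, let $f$ be finitely supported and round it to a nearest integer-valued function $f_0$. The function $\rho=|f-f_0|$ is the distance from $f$ to $\mathbb Z$. Since $\zeta$ is integral, $|d\rho|\le|\zeta-df|$ pointwise. Hence $\|\rho\|_2\le K_2\|\zeta-df\|_2$. As $\zeta-df_0$ is also integral,
$$\tfrac1{10}\|\zeta\|_1\le\|\zeta-df_0\|_1\le\|\zeta-df_0\|_2^2\le\big(1+2K_2\sqrt{|S|}\big)^2\,\|\zeta-df\|_2^2 .$$
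This gives $\gamma$ independent of $R$ and $n$. Q.E.D.

We now superpose random translates of these hypersurfaces and pass to a limit.

**3.4. Theorem.** *If $\mathrm H_1^{\rm uf}(G)\ne0$, then $G$ has a free malleable action, weakly contained in the Bernoulli shift, with cocycles $c_t$ into $\mathbb Z$, $0\le t\le1$, such that $c_t-c_{t'}$ is not cohomologous to a homomorphism for any $t\ne t'$.*

*Proof.* *The action.* Let $R_n$ be finite sets increasing to the set of all relators, and take $\zeta_n$ from 3.3 for $(R_n,n)$. Let $N_k^n(t)$, $k\in G$, be independent continuous-time simple random walks on $\mathbb Z$, started at $0$, with jump rate $1/\|\zeta_n\|_1$. Put
$$a^n_t(s,g)=\sum_kN^n_k(t)\,\zeta_n(s,gk).$$
Restricting to rational $t\in[0,1]$, we view $a^n$ as a random point of
$$X=\mathbb Z^{(\mathbb Q\cap[0,1])\times S\times G}.$$
Let $G$ act on $X$ by $(ha)_t(s,g)=a_t(s,gh)$. With the law of $a^n$, this action is a quotient of a Bernoulli shift.

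Each $a^n_t(s,g)$ is a simple random walk of rate at most $1$, so its moments are bounded uniformly in $n$. Along a subsequence the laws converge to an invariant measure $\mu$, and all joint moments converge. Approximation by cylinder functions shows that $(X,\mu)$ is weakly contained in the Bernoulli shift.

The limit process $a_t$ is centred and has independent increments. For finitely supported $\lambda:S\times G\to\mathbb R$,
$$\Big\|\sum_{s,g}\lambda(s,g)\,(a_t-a_{t'})(s,g)\Big\|_2^2=|t-t'|\,\lim_n\frac1{\|\zeta_n\|_1}\sum_k\Big|\sum_{s,g}\lambda(s,g)\,\zeta_n(s,gk)\Big|^2 .\tag{3.4.1}$$
By $L^2$-continuity, $a_t$ extends to all real $t\in[0,1]$. It remains integer-valued and satisfies (3.4.1).

For a relator $r$ and large $n$ we have $\mathbb E|a^n_t(r,g)|\le1/n$. So $a_t(r,g)=0$ a.e. Therefore $c_t(g,a)=a_t(\bar g,e)$ does not depend on the word $\bar g$ representing $g$, and it defines a cocycle into $\mathbb Z$.

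*Non-triviality.* Let $t\ne t'$ and $b=a_t-a_{t'}$. Suppose that $b(s,e)=\rho(s)+\phi\circ s-\phi$ for all $s$, with $\rho$ a homomorphism and $\phi$ measurable. By 3.1, $\phi\in L^2$. Taking means gives $\rho=0$.

The closed span of the variables $b(s,g)$ is $G$-invariant. Projecting onto it, we may assume that it contains $\phi$. So there are finite combinations $\phi'=\sum\lambda(s,g)\,b(s,g)$ for which
$$\sum_s\|b(s,e)-(\phi'\circ s-\phi')\|_2^2$$
is arbitrarily small. Put $f_n(k)=\sum\lambda(s,g)\,\zeta_n(s,gk)$. By (3.4.1) and 3.3, the displayed quantity equals
$$|t-t'|\,\lim_n\frac{\|\zeta_n-df_n\|_2^2}{\|\zeta_n\|_1}\ge\gamma\,|t-t'| ,$$
a contradiction.

*Malleability.* Define $\theta_t$ on $X\times X$ by exchanging the increments of the two processes up to time $t$:
$$\theta_t(a,a')_q=\big(a'_{q\wedge t}+a_q-a_{q\wedge t},\ \ a_{q\wedge t}+a'_q-a'_{q\wedge t}\big).$$
By independence of increments, $\theta_t$ is a measure preserving involution. It commutes with $G$, and it depends continuously on $t$ by (3.4.1). Moreover, $\theta_0$ is the identity and $\theta_1$ is the flip.

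To make the action free, take its product with the Bernoulli shift $[0,1]^G$, which is malleable [P06]. The product is malleable and weakly contained in the Bernoulli shift. The non-triviality argument applies to it unchanged. Q.E.D.

*3.5. Proof of Theorem 3.* Assume (i). Then (ii) follows from 3.2 and 2.4.

For (iii), let $X$ be malleable and weakly contained in the Bernoulli shift, and let $c$ be a cocycle on $X$. Lift $c$ to $X\times X$ through the first coordinate. Composing this lift with an element $\theta$ of the centralizer gives a cocycle that depends continuously on $\theta$. By 3.2 and 2.4, applied to $X\times X$, its class is locally constant in $\theta$. By malleability, $c(g,x)$ and $c(g,x')$ are cohomologous. All powers of $X$ are ergodic, so Lemma 2.5 applies with $T$ a point.

If (i) fails, Theorem 3.4 gives a free action that violates both (ii) and (iii) with $\Lambda=\mathbb Z$. Q.E.D.

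**3.6. Remarks.** $1^\circ$. The group $\mathbb F_2\times\mathbb Z$ is not in $\mathcal N_1$. To see this, let $C$ be the product of $\mathbb Z$ with a half-tree, and let $\omega_n$ be the restriction of $d1_C$ to $n$ consecutive layers. For each $R$, the norm $\|d_R\omega_n\|_1$ stays bounded. Pairing with the unit flow along a line crossing the boundary of $C$ in each layer gives $\operatorname{dist}(\omega_n)\ge n$.

The Bernoulli shifts of this group are nevertheless cocycle superrigid [P08]. So the weak limits in Theorem 3 cannot be replaced by the Bernoulli shift itself.

$2^\circ$. We leave open whether every non-amenable group with vanishing first $\ell^2$-Betti number has cocycle superrigid Bernoulli shifts for countable targets. By Theorem 1, in a counterexample every finitely generated non-amenable wq-normal subgroup has $\mathrm H_1^{\rm uf}\ne0$. If such a subgroup is exact, it carries the hypersurfaces of Lemma 3.3.
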